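\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\title{Strongly homogeneous Cantor sets in the $3$--sphere are tame}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Claim}{Claim}
\newtheorem*{Thm*}{Theorem}

\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Defn}[Thm]{Definition}

\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\ind}{ind}
\newcommand{\Extloc}{\Ext_{\mathrm{loc}}}
\newcommand{\del}{\partial}
\newcommand{\sm}{\smallsetminus}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\XX}{\mathcal{X}}

\begin{document}

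\begin{abstract}
We prove that a Cantor set in $S^3$ is tame if all of its self-homeomorphisms extend to $S^3$. This settles the $3$--dimensional case of a question going back to Daverman, who built wild examples in every dimension at least five. We show more precisely that a generic self-homeomorphism of a wild Cantor set extends to no neighborhood of it. The proof adapts a principle found in Batelier and Ducoulombier's description of the space of $2$--string links: pieces of a $3$--manifold that can be freely permuted are cut off by surfaces of nonnegative Euler characteristic. In our setting, this follows from an inequality for the Thurston norm, which also restricts the ends of open $3$--manifolds.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{Motivation and context}

A Cantor set is a very symmetric space: any two disjoint nonempty clopen subsets can be exchanged by a homeomorphism that fixes everything else. When the Cantor set lies in the plane, all of its symmetries extend to the ambient space. Antoine \cite{Antoine} discovered that the $3$--sphere contains wild Cantor sets, which no ambient homeomorphism carries into a straight segment. For these, it is natural to ask which symmetries survive. The self-homeomorphisms of a Cantor set $C \subset S^3$ that extend to $S^3$ form a group $\Ext(C)$, often called the homogeneity group of $C$.

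This group can be very small. Following Sher's classification of Antoine necklaces \cite{Sher}, Shilepsky \cite{ShilepskyRigid} found a Cantor set for which it is trivial. Garity, Repov\v{s} and \v{Z}eljko \cite{GRZ} gave such examples with simply connected complement, and Garity and Repov\v{s} \cite{GREnds} realized every finitely generated abelian group. These results concern specially built Cantor sets, whose construction is designed to control the ambient homeomorphisms.

At the other extreme, a Cantor set in $S^n$ is \emph{strongly homogeneous}, or strongly homogeneously embedded, if all of its self-homeomorphisms extend to $S^n$. Tame Cantor sets have this property. In 1979, Daverman \cite{Daverman} constructed strongly homogeneous wild Cantor sets for every $n \geq 5$. Whether they exist for $n=3$ or $n=4$ is one of the problems collected by Garity and Repov\v{s} in \cite{GRProblems}, and to our knowledge both cases have remained open. An arbitrary Cantor set comes with no preferred system of neighborhoods, and the genus of small neighborhoods may be unbounded. Moreover, symmetry does not force tameness for every compact subset of $S^3$: there are wild simple closed curves all of whose self-homeomorphisms extend \cite{ShilepskyCurves}.

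The problem of deciding when the pieces of a $3$--dimensional object can be permuted has a precise answer in another context. Budney \cite{Budney} showed that the prime factors of a long knot move around one another like little squares in the plane. Building on this and on the work of Blair, Burke and Koytcheff \cite{BBK}, Batelier and Ducoulombier \cite{BD} described the space of $2$--string links as a free algebra over a colored operad. They cut the complement of a string link along essential surfaces whose isotopy classes are stable under diffeomorphisms. The freedom of a factor is then read off from the surface that cuts it off. Factors cut off by annuli commute with all the others. The remaining ones are separated by twice-punctured disks, of negative Euler characteristic, and are confined to a linear order.

\subsection*{Present work}

We use this correspondence in the opposite direction. Starting from the assumption that the pieces of a Cantor set can be permuted freely, we show that the simplest surfaces cutting them off are spheres and tori. We then exclude the tori, and the spheres provide tameness. This answers the question in dimension three.

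\begin{Thm*}[Theorem \ref{Main}]
A Cantor set in $S^3$ is strongly homogeneous if and only if it is tame. Moreover, if $C \subset S^3$ is wild, then the self-homeomorphisms of $C$ that extend to an embedding of some neighborhood of $C$ form a meager subset of $\Homeo(C)$.
\end{Thm*}

No assumption is made on the complement of $C$ or on the way it is constructed. The second statement is local, so it holds in any $3$--manifold (Corollary \ref{AnyManifold}). One cannot replace ``meager'' by ``not dense'': the homogeneity group of Bing's wild Cantor set is dense (Proposition \ref{BingDense}).

The first half of the argument does not need the ends of $S^3 \sm C$ to be points of a manifold. It gives the following result, in which tori do occur.

\begin{Thm*}[Theorem \ref{Ends}]
Let $M$ be a connected orientable open $3$--manifold whose space of ends $E$ is a Cantor set. If the homeomorphisms of $M$ induce a nonmeager subgroup of $\Homeo(E)$, then $M$ is exhausted by compact submanifolds bounded by spheres and tori.
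\end{Thm*}

Our debt to \cite{BD} is one of strategy, and none of its theorems is needed in the proofs. Since canonical surfaces are not available here, we work with their minimal complexity, measured as in Thurston's norm \cite{Thurston}. The main tool is the inequality of Theorem \ref{Monogamy}. Its form, and the idea of reassembling three surfaces into four, come from the ``monogamy of mutual information'' proved for areas by Hayden, Headrick and Maloney \cite{HHM}. We supply the control on triple points and spheres that the Euler characteristic requires. Surfaces of minimal genus were used to constrain large groups of homeomorphisms of $3$--manifolds by Pardon \cite{Pardon}. Passing from homogeneity to small homeomorphisms by a Baire category argument is a classical idea, associated with Effros \cite{Effros}.

\subsection*{Organization of the paper}

Section \ref{SecCantor} recalls Bing's criterion for tameness and defines the complexity of a clopen piece of a Cantor set. Section \ref{SecCut} proves two inequalities for this complexity. In Section \ref{SecSelf}, we turn extension properties into self-embeddings of small neighborhoods and deduce that the complexity vanishes. Section \ref{SecTame} deals with spheres and tori, proves the main theorem and discusses its sharpness.

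\subsection*{Further directions}

We do not settle the case of $S^4$, as our arguments are specific to surfaces in $3$--manifolds. It would also be interesting to apply the method to strongly homogeneous $2$--spheres in $S^3$. The obstacle is that a surface separating two parts of a $2$--sphere has to meet it, so the complexity used here has no obvious analogue.

\section*{General framework and notations}

This section lists our conventions and the standard results that we use.

\subsection*{Cantor sets}

A Cantor set is a nonempty compact metrizable space that is totally disconnected and has no isolated point. All Cantor sets are homeomorphic, and a nonempty clopen subset of a Cantor set $C$ is again one. The group $\Homeo(C)$ acts transitively on the points of $C$, and on its nonempty proper clopen subsets. It is a Polish group for the uniform topology. A \emph{partition} $\PP$ of $C$ is a finite partition into nonempty clopen parts. The subgroups $\Homeo(C,\PP)$ of homeomorphisms preserving each part form a basis of neighborhoods of the identity.

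\subsection*{Manifolds and surfaces}

Submanifolds are smooth, and corners are rounded when necessary. Embeddings and homeomorphisms are only assumed to be continuous. By Alexander's theorem, a sphere in $S^3$ bounds a ball on each side. We also use the approximation theorem: a homeomorphism $U \to U'$ between smooth $3$--manifolds without boundary can be approximated by a diffeomorphism $U \to U'$, within any positive continuous error function \cite[Theorem~36.1]{Moise}, \cite{Munkres}.

For a closed orientable surface $S$, we write $\chi_-(S)$ for the sum of $\max(0,-\chi(S_0))$ over the components $S_0$ of $S$. Suppose that a disk $D$ meets $S$ transversally and exactly along $\del D$. \emph{Surgery} along $D$ replaces a thin annulus around $\del D$ in $S$ by two parallel copies of $D$. It never increases $\chi_-$.

\subsection*{Baire category}

Continuous images of Polish spaces in a Polish space, and countable unions of such images, are analytic and so have the Baire property. By Pettis' theorem \cite[Theorem~9.9]{Kechris}, if a subset $Z$ of a Polish group has the Baire property and is not meager, then $Z^{-1}Z$ is a neighborhood of the identity.

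\section{Cantor sets and their enclosures}
\label{SecCantor}

We first recall what tameness means and how it can be recognized. We then introduce the surfaces along which Cantor sets will be cut, in a setting that also covers the ends of open manifolds.

\subsection{Tameness and extension groups}

\begin{Defn}
A Cantor set $C \subset S^3$ is \emph{tame} if a homeomorphism of $S^3$ carries it onto the middle-third set in a straight segment of $\mathbb{R}^3 \subset S^3$. It is \emph{wild} otherwise.
\end{Defn}

\begin{Thm}[Bing \cite{BingTame}]
\label{BingCriterion}
A Cantor set $C \subset S^3$ is tame if and only if, for every $\varepsilon>0$, it is covered by the interiors of finitely many disjoint balls of diameter less than $\varepsilon$.
\end{Thm}

\begin{Defn}
We denote by $\Ext(C)$ the group of homeomorphisms of $C$ that extend to homeomorphisms of $S^3$. We denote by $\Extloc(C)$ the set of those that extend to an embedding in $S^3$ of some neighborhood of $C$.
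\end{Defn}

By invariance of domain, $\Extloc(C)$ is a subgroup of $\Homeo(C)$. It contains $\Ext(C)$. Every homeomorphism of a planar Cantor set extends to the plane \cite[Chapter~13]{Moise}, hence to $\mathbb{R}^3$ and to $S^3$. Thus $\Ext(C)=\Homeo(C)$ when $C$ is tame.

\subsection{Punctured manifolds and enclosures}

\begin{Defn}
A \emph{punctured manifold} is a pair $(N,E)$, where $N$ is a compact metric space, $E$ is a closed totally disconnected subset, and $N \sm E$ is an orientable smooth $3$--manifold with compact boundary $\del N$. We write $\inter N = N \sm \del N$.
\end{Defn}

\begin{Ex}
The main example consists of a compact $3$--dimensional submanifold $N \subset S^3$ and a Cantor set $E$ in its interior. For a second example, let $M$ be a connected orientable open $3$--manifold, with end compactification $\overline{M}=M \cup E$. If $K \subset M$ is a compact $3$--dimensional submanifold, then $(\overline{M} \sm \inter K, E)$ is a punctured manifold.
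\end{Ex}

\begin{Defn}
Let $(N,E)$ be a punctured manifold and $A$ a clopen subset of $E$. An \emph{enclosure} of $A$ is a compact set $R \subset \inter N$ such that
\begin{enumerate}[leftmargin=*, label=(\roman*), font=\itshape]
\item $R \cap E = A$;
\item $R \sm E$ is a $3$--dimensional submanifold of $N \sm E$ whose boundary $\del R$ is compact and is the frontier of $R$ in $N$.
\end{enumerate}
The \emph{complexity} $x(A)$ is the minimum of $\chi_-(\del R)$ over the enclosures $R$ of $A$.
\end{Defn}

Enclosures always exist. Take a continuous function on $N$, smooth on $N \sm E$, equal to $1$ near $A$ and to $0$ near $\del N \cup (E \sm A)$. Its superlevel set at a regular value in $(0,1)$ is an enclosure of $A$. Neither $R$ nor $\del R$ is required to be connected. The equality $x(A)=0$ means that $A$ has an enclosure bounded by spheres and tori.

\section{Cut-and-paste inequalities}
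\label{SecCut}

We fix a punctured manifold $(N,E)$ and compare the complexities of several clopen sets. We begin by simplifying the intersections of three enclosures. Their boundaries can then be cut and reassembled with no increase in complexity.

\subsection{Faces}

Let $R_1$, $R_2$ and $R_3$ be enclosures, with boundaries $S_1$, $S_2$ and $S_3$. They are \emph{in general position} if the $S_i$ are pairwise transverse and meet transversally at their triple points. Below, $\{i,j,k\}=\{1,2,3\}$.

\begin{Defn}
A \emph{face} is the closure of a component of some $S_i \sm (S_j \cup S_k)$. If a face $f$ has $c(f)$ corners, its \emph{index} is
\[
\ind(f)=\tfrac{1}{4}c(f)-\chi(f).
\]
\end{Defn}

Crossing $S_j$ changes membership in $R_j$. Hence the two sides of a double curve in $S_i$ belong to different faces, as do the four quadrants at a triple point. Each face is therefore an embedded compact surface, whose corners are triple points. At each corner, its boundary passes from $S_j$ to $S_k$ or conversely, so $c(f)$ is even.

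\begin{Lem}
\label{GoodPosition}
Any three clopen sets $A_1, A_2, A_3 \subset E$ have enclosures $R_i$ in general position such that $\chi_-(S_i)=x(A_i)$ and every face is a sphere or has nonnegative index.
\end{Lem}

\begin{proof}
Among the triples of enclosures in general position with $\chi_-(S_i)=x(A_i)$, consider those with the fewest triple points. Choose one of them with the fewest double curves. A face of negative index that is not a sphere is a disk $f \subset S_i$ with zero or two corners. We exclude both cases.

Suppose that $f$ has no corner. Then $\del f$ is a component of $S_i \cap S_j$, say, and $f$ is disjoint from $S_k$. Add a thin product neighborhood of $f$ to $R_j$, or remove it from $R_j$, according to whether the interior of $f$ is outside or inside $R_j$. The result is an enclosure of $A_j$ whose boundary is obtained from $S_j$ by surgery along $f$, so it still realizes $x(A_j)$. One double curve has disappeared and no intersection has been created, which is a contradiction.

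Suppose that $f$ has two corners. It has a neighborhood $D \times [-1,1]$ in $\inter N \sm E$ that meets $S_i$, $S_j$ and $S_k$ in $D \times \{0\}$, $\alpha \times [-1,1]$ and $\beta \times [-1,1]$, respectively. Here $D$ is a disk, and $\alpha$ and $\beta$ are arcs crossing twice and cobounding $f$. Move $R_j$ by an isotopy supported in this neighborhood that pushes $\alpha$ off $\beta$ at level $0$. After a small perturbation away from $S_i$, the triple is in general position and has two fewer triple points. This is again a contradiction.
\end{proof}

\subsection{The inequalities}

\begin{Thm}
\label{Monogamy}
Let $A$, $B$ and $D$ be disjoint clopen subsets of $E$. Then
\begin{align}
x(A \cup B) &\leq x(A)+x(B), \label{Sub}\\
x(A)+x(B)+x(D)+x(A \cup B \cup D) &\leq x(A \cup B)+x(B \cup D)+x(A \cup D). \label{Four}
\end{align}
\end{Thm}

\begin{proof}
Consider a triple provided by Lemma \ref{GoodPosition}. In the sums below, the faces that are spheres are omitted, so every term is nonnegative. Such a face is a whole component of any of the surfaces considered, and contributes nothing to $\chi_-$.

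Let $S$ be a component of some $S_i$ that is not a spherical face, and let $v$ be its number of triple points. The double curves form a $4$--valent graph on $S$, possibly with extra circles. Thus $\chi(S)=\sum_{f \subset S} \chi(f)-v$ and $\sum_{f \subset S} c(f)=4v$. It follows that $-\chi(S)=\sum_{f \subset S}\ind(f) \geq 0$, and hence
\begin{equation}
\label{Total}
\chi_-(S_1)+\chi_-(S_2)+\chi_-(S_3)=\sum_f \ind(f).
\end{equation}

Now let $Q$ be either $R_1 \cup R_2 \cup R_3$ or the closure of one of the sets $(R_i \cap R_j) \sm R_k$. Once its corners are rounded, $Q$ is an enclosure. Its boundary is a union of faces, three of which meet at each triple point lying on it. A component $S$ of $\del Q$ with $v$ triple points thus satisfies $\chi(S)=\sum_{f \subset S} \chi(f)-v/2$ and $\sum_{f \subset S} c(f)=3v$, unless it is a spherical face. This gives
\[
-\chi(S)=\sum_{f \subset S} \ind(f)-\tfrac{1}{4}v \leq \sum_{f \subset S} \ind(f).
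\]
The right-hand side is nonnegative, so it also bounds $\chi_-(S)$. Therefore
\begin{equation}
\label{Octant}
\chi_-(\del Q) \leq \sum_{f \subset \del Q} \ind(f).
\end{equation}

To prove \eqref{Sub}, start from the sets $A$, $B$ and $\emptyset$, and take $Q=R_1 \cup R_2 \cup R_3$. It encloses $A \cup B$, and the result follows from \eqref{Total} and \eqref{Octant}.

To prove \eqref{Four}, start from the sets $A \cup B$, $B \cup D$ and $A \cup D$. The four possible regions $Q$ then enclose $A$, $B$, $D$ and $A \cup B \cup D$. Each face lies in the boundary of exactly one of them. Indeed, these boundaries are the frontiers of the four regions whose points belong to an even number of the $R_i$, and the parity changes when a face is crossed. Summing \eqref{Octant} over the four regions and using \eqref{Total} gives \eqref{Four}.
\end{proof}

\section{Self-embeddings}
\label{SecSelf}

The complexity depends on the neighborhood $N$, which an ambient homeomorphism has no reason to preserve. This section shows that self-embeddings of $N$ are enough to control it, and that a Baire category argument provides many of them. We conclude with the application to open manifolds.

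\subsection{Flexible sets}

\begin{Defn}
A \emph{self-embedding} of a punctured manifold $(N,E)$ is an embedding $e \colon N \to \inter N$ such that $e(E)=E$ and $e(\inter N)$ is open. A clopen Cantor set $P \subset E$ is \emph{flexible} if every homeomorphism of $E$ supported in $P$ is the restriction of a self-embedding.
\end{Defn}

\begin{Lem}
\label{Transport}
Let $\varphi \in \Homeo(E)$ be the restriction of a self-embedding, and let $R$ be an enclosure of $A$. Then $\varphi(A)$ has an enclosure whose boundary is diffeomorphic to $\del R$.
\end{Lem}

\begin{proof}
The self-embedding $e$ maps $\inter N \sm E$ homeomorphically onto an open subset of itself. Approximate this homeomorphism by a diffeomorphism onto the same subset, with an error tending to zero near $E \cup \del N$. Extended by $e$ on $E \cup \del N$, it becomes a continuous injection $e' \colon N \to \inter N$, hence an embedding. The set $e'(\inter N)=e(\inter N)$ is open, so $e'(R)$ is the required enclosure.
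\end{proof}

\begin{Prop}
\label{Vanishing}
If $P \subset E$ is flexible, then $x(A)=0$ for every clopen subset $A$ of $P$.
\end{Prop}

\begin{proof}
Any nonempty proper clopen subset of $P$ is carried onto any other by a homeomorphism of $E$ supported in $P$. By Lemma \ref{Transport}, all these subsets have the same complexity $x_0$. Choose disjoint nonempty clopen sets $A, B, D \subset P$ whose union is not $P$. Inequality \eqref{Four} reads $4x_0 \leq 3x_0$, so $x_0=0$. The case of $P$ itself follows from \eqref{Sub}.
\end{proof}

\subsection{From extensions to self-embeddings}

For a punctured manifold $(N,E)$, we denote by $s$ a self-embedding obtained by pushing inward along a collar of $\del N$. It is the identity near $E$.

\begin{Prop}
\label{Baire}
Let $C \subset S^3$ be a Cantor set such that $\Extloc(C)$ is not meager. Then $C$ has a neighborhood $W \neq S^3$ with the following property. For every compact $3$--dimensional submanifold $N \subset W$ containing $C$ in its interior, $C$ has a partition whose parts are flexible in $(N,C)$.
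\end{Prop}

\begin{proof}
For a compact neighborhood $W$ of $C$, let $\XX_W$ be the space of embeddings $g \colon W \to S^3$ with $g(C)=C$, in the uniform topology. It is a $G_\delta$ subset of the space of all continuous maps, so it is Polish. Restriction defines a continuous map $r \colon \XX_W \to \Homeo(C)$. The group $\Extloc(C)$ is the union of the sets $r(\XX_W)$ as $W$ runs over a countable basis of compact neighborhoods different from $S^3$. We can thus fix $W$ such that $r(\XX_W)$ is not meager.

Let $N \subset W$ be as in the statement. We claim that each $g_0 \in \XX_W$ has an open neighborhood $\VV$ such that
\begin{equation}
\label{Nested}
g(s(N)) \subset g'(\inter N) \quad \text{for all } g,g' \in \VV.
\end{equation}
Choose a small $\delta>0$ such that the $3\delta$--neighborhood of the compact set $g_0(s(N))$ lies in the open set $g_0(\inter N)$. Let $\VV$ be the open ball of radius $\delta$ around $g_0$. A point $q \in g(s(N))$ lies in $g_0(\inter N)$, at a distance greater than $2\delta$ from $g_0(\del N)$. The restriction of $g_0$ to $N$ has degree $\pm 1$ over $q$. During the geodesic homotopy from $g_0$ to $g'$, the image of $\del N$ avoids $q$. So the restriction of $g'$ also has degree $\pm 1$ over $q$, which proves \eqref{Nested}.

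Countably many such sets $\VV$ cover $\XX_W$, so $r(\VV)$ is nonmeager for one of them. It is also analytic. By Pettis' theorem, $r(\VV)^{-1}r(\VV)$ contains $\Homeo(C,\PP)$ for some partition $\PP$. Any $\varphi \in \Homeo(C,\PP)$ can then be written $r(g')^{-1}r(g)$ with $g,g' \in \VV$. By \eqref{Nested} and invariance of domain, $(g')^{-1} \circ g \circ s$ is a self-embedding of $(N,C)$. It restricts to $\varphi$, so every part of $\PP$ is flexible.
\end{proof}

\subsection{Ends of open manifolds}

\begin{Thm}
\label{Ends}
Let $M$ be a connected orientable open $3$--manifold whose space of ends $E$ is a Cantor set. Suppose that the image of $\Homeo(M) \to \Homeo(E)$ is not meager. Then every compact subset of $M$ lies in a compact $3$--dimensional submanifold whose boundary components are spheres and tori.
\end{Thm}

\begin{proof}
We identify $\Homeo(M)$ with the Polish group $G$ of homeomorphisms of $\overline{M}$ preserving $E$, and write $r \colon G \to \Homeo(E)$ for the restriction. Let $K \subset M$ be a compact $3$--dimensional submanifold and $N=\overline{M} \sm \inter K$. The elements $g \in G$ with $g(s(N)) \subset \inter N$ form a neighborhood of the identity. It contains $\VV^{-1}\VV$ for some open neighborhood $\VV$ of the identity. Countably many translates of $\VV$ cover $G$, so $r(\VV)$ is not meager. By Pettis' theorem, $r(\VV^{-1}\VV)$ contains some $\Homeo(E,\PP)$.

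For $g \in \VV^{-1}\VV$, the map $g \circ s$ is a self-embedding of $(N,E)$. Hence the parts of $\PP$ are flexible, and Proposition \ref{Vanishing} and \eqref{Sub} give $x(E)=0$. Let $R$ be an enclosure of $E$ bounded by spheres and tori. The closure of $\overline{M} \sm R$ is a compact submanifold of $M$ that contains $K$ and has boundary $\del R$.
\end{proof}

\begin{Rem}
Tori cannot be omitted from this statement. If $C \subset S^2$ is a Cantor set, every homeomorphism of the space of ends of $(S^2 \sm C) \times S^1$ is induced by a homeomorphism of this manifold. The manifold is irreducible and has more than one end, so it has no exhaustion bounded by spheres. Its ends are permuted by moving them around in the surface factor, just as the prime factors of a knot are permuted in \cite{Budney}.
\end{Rem}

\section{Tameness results}
\label{SecTame}

We return to Cantor sets in $S^3$. After isolating the part of a Cantor set that can be covered by balls, we show that the rest cannot be flexible. We end with two consequences and an example.

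\subsection{Spheres}

In this subsection and the next, $N \subset S^3$ is a compact $3$--dimensional submanifold such that $S^3 \sm N$ is nonempty and connected. The \emph{inside} of a closed connected surface $S \subset \inter N$ is the closure of the component of $S^3 \sm S$ that does not contain $S^3 \sm N$. It lies in $\inter N$, and it is a ball when $S$ is a sphere.

We will use the following \emph{parity rule}. When $S$ is surgered along a disk in $\inter N$, a point away from the disk lies inside $S$ if and only if it lies inside an odd number of components of the new surface. To see this, count intersections modulo $2$ with an arc that joins the point to $S^3 \sm N$ and avoids the region of the surgery.

\begin{Defn}
The punctured manifold $(N,E)$ is \emph{irreducible} if the inside of every sphere in $\inter N \sm E$ is disjoint from $E$.
\end{Defn}

\begin{Lem}
\label{Spheres}
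Let $C \subset \inter N$ be a Cantor set, and let $O$ be the open subset of $C$ consisting of the points that lie inside some sphere in $\inter N \sm C$. Suppose that $O$ is closed. Then $O$ is covered by the interiors of finitely many disjoint balls in $\inter N$, and $(N, C \sm O)$ is irreducible.
\end{Lem}

\begin{proof}
By compactness, $O$ is covered by the insides of finitely many spheres in $\inter N \sm C$. We make them disjoint one at a time. Let $\mathcal{S}$ be a finite family of disjoint spheres in $\inter N \sm C$, and let $\Sigma$ be another one, transverse to them. Repeated surgery along innermost disks of the members of $\mathcal{S}$ turns $\Sigma$ into a union of disjoint spheres in $\inter N \sm C$ that avoid $\mathcal{S}$. By the parity rule, each point of $C$ inside $\Sigma$ is inside one of the new spheres. At the end of this process, the outermost spheres bound disjoint balls $B_1, \dots, B_m$ covering $O$. By definition of $O$, these balls avoid $C \sm O$.

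Now let $\Sigma$ be a sphere in $\inter N$ that avoids $C \sm O$. Enlarge the $B_i$ slightly, keeping them disjoint from one another and from $C \sm O$, and within $\inter N$. An isotopy supported in the larger balls moves $\Sigma$ off the original ones, and does not change which points of $C \sm O$ lie inside it. The new sphere avoids $C$, so every point of $C$ inside it belongs to $O$. Hence no point of $C \sm O$ lies inside $\Sigma$.
\end{proof}

\subsection{Tori}

The next lemma is where we use that $E$ consists of points of a manifold. A sufficiently small clopen piece of $E$ lies in a small ball, although the boundary of this ball may meet the rest of $E$.

\begin{Lem}
\label{Tori}
Suppose that $(N,E)$ is irreducible and that $P \subset E$ is flexible. Then no torus in $\inter N \sm E$ separates two points of $P$ in $S^3$.
\end{Lem}

\begin{proof}
Suppose that $T$ is such a torus. Let $R$ be its inside and $A=R \cap E$. Choose balls $B_1 \subset \inter R$ and $B_2 \subset S^3 \sm R$ centered at points of $P$. Choose nonempty clopen sets
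\[
A_1 \subset P \cap \inter B_1 \quad \text{and} \quad A_2 \subset P \cap \inter B_2,
\]
with $A_1 \neq A$. Some homeomorphism of $E$ supported in $P$ exchanges $A_1$ and $A_2$ and fixes all other points. It carries $A$ onto
\[
A'=(A \sm A_1) \cup A_2 .
\]
By Lemma \ref{Transport}, there is a torus in $\inter N \sm E$ whose inside meets $E$ in $A'$. Among all such tori transverse to $T$, let $T'$ be one that meets $T$ in the fewest curves, and let $R'$ be its inside. Note that
\begin{equation}
\label{Quadrants}
(R \sm R') \cap E=A_1 \quad \text{and} \quad (R' \sm R) \cap E=A_2.
\end{equation}

\begin{Claim}
The intersection $T \cap T'$ is nonempty, and its curves are essential in both tori.
\end{Claim}

\begin{proof}
If $T$ and $T'$ were disjoint, their insides would be nested or disjoint. This is impossible because $A \cap A'$, $A_1$ and $A_2$ are nonempty.

Suppose that a curve of $T \cap T'$ bounds a disk in $T$, and surger $T'$ along an innermost such disk. The result is either a sphere, or a sphere and a torus. By irreducibility, the inside of the sphere avoids $E$. Since $A' \neq \emptyset$, the parity rule excludes the first case. In the second, it shows that the inside of the new torus meets $E$ in $A'$. This torus meets $T$ in fewer curves, contrary to the choice of $T'$.

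So all the curves are essential in $T$. If one of them bounded a disk in $T'$, surgery along an innermost such disk would turn $T$ into a sphere whose inside meets $E$ in $A$. This contradicts irreducibility.
\end{proof}

The curves of $T \cap T'$ therefore cut $T'$ into annuli, and they all represent the same nonzero class $h \in H_1(T)$ up to sign. Let $X_1=R$ and $X_2=S^3 \sm \inter R$ be the two sides of $T$. The Mayer--Vietoris sequence gives an isomorphism
\[
H_1(T) \cong H_1(X_1) \oplus H_1(X_2).
\]
We can thus fix $i \in \{1,2\}$ such that $h$ is nonzero in $H_1(X_i)$. We also fix a point $a \in A_i$.

\begin{Claim}
Some sphere in $\inter X_i \sm (A_i \cup T')$ separates $a$ from $T$.
\end{Claim}

\begin{proof}
Consider the spheres in $\inter X_i \sm A_i$ that are transverse to $T'$ and separate $a$ from $T$. They are allowed to meet $E \sm A_i$ and to leave $N$. A small perturbation of $\del B_i$ is one of them. Choose one, $\Sigma$, that meets $T'$ in the fewest curves.

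A curve of $\Sigma \cap T'$ lies in one of the annuli making up $T' \cap X_i$. It lies on a sphere in $X_i$, so it is null-homologous in $X_i$. The core of the annulus represents $\pm h \neq 0$, so the curve bounds a disk in the interior of the annulus. An innermost such disk lies in $\inter X_i \sm A_i$. Surgery along it replaces $\Sigma$ by two spheres in $\inter X_i \sm A_i$. Counting intersections modulo $2$ with an arc from $a$ to $T$ shows that one of them separates $a$ from $T$. It meets $T'$ in fewer curves than $\Sigma$ does. We conclude that $\Sigma \cap T'$ is empty.
\end{proof}

The set $T \cup T'$ is connected and avoids this sphere $\Sigma$. So the ball $B$ bounded by $\Sigma$ and containing $a$ is disjoint from $T \cup T'$. It lies in $R \sm R'$ if $i=1$, and in $R' \sm R$ if $i=2$. In both cases $B \subset \inter N$, and $B \cap E \subset A_i$ by \eqref{Quadrants}. Since $\Sigma$ avoids $A_i$, it is a sphere in $\inter N \sm E$ whose inside contains $a$. This contradicts irreducibility.
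\end{proof}

\subsection{Strongly homogeneous Cantor sets are tame}

We can now prove the main result.

\begin{Thm}
\label{Main}
For a Cantor set $C \subset S^3$, the following are equivalent:
\begin{enumerate}[leftmargin=*, label=(\roman*), font=\itshape]
\item $C$ is tame;
\item $C$ is strongly homogeneous;
\item $\Extloc(C)$ is not meager in $\Homeo(C)$.
\end{enumerate}
\end{Thm}

\begin{proof}
We saw in Section \ref{SecCantor} that (i) implies (ii), and (ii) implies (iii) by Baire's theorem. Assume (iii), let $W$ be given by Proposition \ref{Baire}, and fix $\varepsilon>0$.

Since $C$ is totally disconnected, it lies in the interior of a compact $3$--dimensional submanifold $N \subset W$ whose components have diameter less than $\varepsilon$. We may assume that $S^3 \sm N$ is connected. Indeed, $S^3 \sm C$ is connected, so we can join the components of $S^3 \sm N$ by arcs avoiding $C$ and remove thin tubes around these arcs from $N$.

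Let $\PP$ be a partition of $C$ into parts that are flexible in $(N,C)$, and let $O \subset C$ be the set defined in Lemma \ref{Spheres}. The homeomorphisms of $C$ supported in a given part act transitively on that part, and they preserve $O$ by Lemma \ref{Transport}. Hence $O$ is a union of parts, and in particular it is closed. By Lemma \ref{Spheres}, $(N,E)$ is irreducible for $E=C \sm O$.

Suppose that $E$ is nonempty, and let $P \subset E$ be a part of $\PP$. A self-embedding of $(N,C)$ that induces a homeomorphism supported in $P$ preserves $E$. So $P$ is also flexible in $(N,E)$. Let $A$ be a nonempty proper clopen subset of $P$. By Proposition \ref{Vanishing}, it has an enclosure in $(N,E)$ bounded by spheres and tori. A generic arc from a point $a \in A$ to a point $b \in P \sm A$ crosses this boundary an odd number of times. Thus one of its components separates $a$ from $b$. This component is not a sphere by irreducibility, and it is not a torus by Lemma \ref{Tori}. We have reached a contradiction.

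Therefore $O=C$, and Lemma \ref{Spheres} covers $C$ by the interiors of finitely many disjoint balls in $N$. Each of them lies in one component of $N$, so it has diameter less than $\varepsilon$. Theorem \ref{BingCriterion} shows that $C$ is tame.
\end{proof}

\begin{Cor}
Every wild Cantor set $C \subset S^3$ is the image of continuum many embeddings $C \to S^3$, no two of which differ by a homeomorphism between neighborhoods of $C$.
\end{Cor}

\begin{proof}
The map $(\varphi,\psi) \mapsto \varphi\psi^{-1}$ is continuous and open, and $\Extloc(C)$ is meager. So the pairs with $\varphi\psi^{-1} \in \Extloc(C)$ form a meager subset of $\Homeo(C)^2$. Mycielski's theorem \cite[Theorem~19.1]{Kechris} gives a Cantor set of pairwise unrelated homeomorphisms.
\end{proof}

The group $\Extloc(C)$ is defined in the same way for a Cantor set in any $3$--manifold without boundary. In that setting, we take the condition of Theorem \ref{BingCriterion} as the definition of tameness.

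\begin{Cor}
\label{AnyManifold}
Let $C$ be a Cantor set in a $3$--manifold without boundary. If $\Extloc(C)$ is not meager, then $C$ is tame.
\end{Cor}

\begin{proof}
As in the proof of Proposition \ref{Baire}, $\Extloc(C)$ is a countable union of continuous images of Polish spaces. It is a subgroup, so by Pettis' theorem it contains some $\Homeo(C,\PP)$. Refine $\PP$ so that each part $P$ lies in a chart $\mathbb{R}^3 \subset S^3$. Every homeomorphism of $P$ extends to an embedding of a neighborhood of $P$ in this chart. By Theorem \ref{Main}, $P$ is covered by the interiors of disjoint, arbitrarily small balls. When they are small enough, the balls used for different parts are disjoint as well.
\end{proof}

\subsection{A wild Cantor set with a dense homogeneity group}

Theorem \ref{Main} does not follow from the mere existence of many symmetries. We illustrate this with a classical example, for which the following elementary observation may be known.

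Let $V=S^1 \times D^2$. Call a finite family of disjoint orientation-preserving smooth embeddings $V \to S^3$ \emph{trivial} if their cores form an unlink and all their framings are zero. Two trivial families of the same size are ambient isotopic, with any prescribed matching of their members. Fix a trivial embedding $u$. Let $b_0, b_1 \colon V \to \inter V$ be disjoint embeddings whose cores form the Bing double of the core of $V$, parametrized so that the pair $(ub_0,ub_1)$ is trivial. For a binary word $w=w_1 \cdots w_n$, set $u_w=ub_{w_1} \cdots b_{w_n}$.

Each infinite word $\omega$ determines the continuum $\bigcap_w u_w(V)$, where $w$ runs over the prefixes of $\omega$. Bing \cite{BingHorned} proved that collapsing each of these continua to a point gives back $S^3$. Their images form a wild Cantor set $C_B$, which we identify with $\{0,1\}^{\mathbb{N}}$; see also \cite{Wright}.

\begin{Prop}
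\label{BingDense}
The group $\Ext(C_B)$ is dense in $\Homeo(C_B)$.
\end{Prop}

\begin{proof}
A member $v$ of a trivial family is isotopic to $u$ and is split from the other members by a ball. Replacing it by $vb_0$ and $vb_1$ thus gives another trivial family. It follows that $(u_{w^1}, \dots, u_{w^m})$ is trivial whenever the cylinders with prefixes $w^1, \dots, w^m$ partition $\{0,1\}^{\mathbb{N}}$. Given a second such list $z^1, \dots, z^m$, there is then a homeomorphism $H$ of $S^3$ with $Hu_{w^i}=u_{z^i}$ for every $i$. It permutes the collapsed continua, so it descends to the quotient. Its restriction to $C_B$ is the map $w^i\omega \mapsto z^i\omega$.

Let $\varphi \in \Homeo(C_B)$ and let $\PP$ be a partition. Splitting a cylinder in two raises the number of cylinders by one. So for each part $P$, we can write $P$ and $\varphi(P)$ as disjoint unions of the same number of cylinders. The construction above gives $\psi \in \Ext(C_B)$ with $\psi(P)=\varphi(P)$ for all $P \in \PP$. Such maps $\psi$ converge to $\varphi$ as the mesh of $\PP$ tends to zero.
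\end{proof}

\end{document}
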